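\documentclass[a4paper,11pt]{amsart}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{Lemma}[thm]{Lemma}
\newtheorem{Proposition}[thm]{Proposition}
\newtheorem{Corollary}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem{Definition}[thm]{Definition}
\newtheorem{Remark}[thm]{Remark}
\newtheorem{say}[thm]{}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\OO}{\mathcal{O}}

\begin{document}

\title[Specialization of varieties birational to Fano varieties]{On the specialization of varieties birational to Fano varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 14E08, 14J45, 14D06; Secondary 14E30, 14M22, 14J30.}
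\keywords{Specialization, Fano varieties, Calabi-Yau pairs, conic bundles}

\begin{abstract}
Rationality is preserved under specialization in smooth projective families. We prove that being birational to a variety of Fano type, or to a log canonical Calabi-Yau pair, is not. For every $n\geq 3$ we construct a smooth projective family of rationally connected $n$-folds over a curve in which all fibers but one are birational to klt Fano varieties, while the remaining fiber is not birational to any log canonical Calabi-Yau pair.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
A normal projective variety $Y$ is of Fano type if it carries a boundary $\Theta$ for which $(Y,\Theta)$ is klt and $-(K_Y+\Theta)$ is ample. Up to birational equivalence these are the same as Fano varieties with klt singularities. They are rationally connected \cite{Zh06}, so the varieties birational to them form a class lying between the rational and the rationally connected ones. P. Cascini and Y. Gongyo asked whether this class contains all rationally connected varieties \cite{CG13}, and I. Krylov showed that it does not \cite{Kr18}.

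A wider class is given by Calabi-Yau pairs, that is projective log canonical pairs $(Y,\Theta)$ with $K_Y+\Theta\sim_{\QQ}0$. Every variety of Fano type underlies such a pair. J. Koll\'ar considered an even weaker numerical notion, in which no condition is imposed on the singularities, and studied which conic bundles are birational to such pairs \cite{Ko17}.

The two ends of this range of birational properties behave well in smooth projective families. Rational connectedness is invariant under deformation \cite{KMM92}. Rationality specializes: if the fibers over a punctured curve are rational then so is the central fiber. This was proved by T. de Fernex and D. Fusi for $3$-folds \cite{dFF13}, and by M. Kontsevich and Yu. Tschinkel in all dimensions \cite{KT19}, after the work of J. Nicaise and E. Shinder on stable rationality \cite{NS19}.

In this paper we consider the same problem for the intermediate properties: does being birational to a Fano variety, or to a Calabi-Yau pair, specialize? As far as we know this was open in every dimension $n\geq 3$. For the behavior in families of the Fano type condition itself see \cite{CLZ25}. There are reasons to expect a positive answer. By \cite{KT19} the birational type of a smooth central fiber depends only on that of the generic fiber, and by \cite{LX14} a family of klt Fano varieties over a punctured curve acquires a klt Fano limit after a base change. We show that the answer is negative for both properties, and that one family suffices for both.

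\begin{thm}\label{main1}
For every $n\geq 3$ there are an open neighborhood $T\subset\mathbb{A}^1$ of $0$ and a smooth projective morphism $\mathcal{X}\rightarrow T$, whose fibers are rationally connected $n$-folds, such that
\begin{itemize}
\item[-] for all $t\neq 0$ the fiber $X_t$ is unirational and birational to a klt Fano variety;
\item[-] the fiber $X_0$ is not birational to any Calabi-Yau pair. In particular, it is not birational to any variety of Fano type.
\end{itemize}
\end{thm}

The bound on $n$ is sharp, since in dimension at most two a variety of Fano type is rational, and rationality is a deformation invariant. For $n=3$ the central fiber is a degenerate member of a family of conic bundles introduced in \cite[Example 20]{Ko17}.

\begin{thm}\label{main2}
Let $k\geq 74$, let $f\in\CC[x_0,x_1]$ be a sextic form with distinct roots, and let $A\in\CC[x_0,x_1,x_2]$ be a very general form of degree $2k-6$. Then the conic bundle over $\PP^2$
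$$X=\{y_2^2=Ay_0^2+2x_2^ky_0y_1+fy_1^2\}$$
is a smooth rationally connected $3$-fold with $|-K_X|\neq\emptyset$, and it is not birational to any Calabi-Yau pair.
\end{thm}

So, already for rationally connected $3$-folds, Koll\'ar's numerical notion is birationally weaker than the log canonical one. The obstructions in \cite{Kr18} and \cite{Ko17} come from a lack of anti-pluricanonical divisors, while in Theorem \ref{main2} such divisors exist and it is their singularities that must be controlled, on every birational model.

The proof runs as follows. Adapting an argument of \cite{Ko17}, we show that the boundary of a Calabi-Yau model of $X$ contains, with coefficient close to one, a double section of Kodaira dimension at most zero. We prove that any such double section has the same function field as $\{y_0=0\}$, which is a cone over a curve of genus two. This is incompatible with log canonicity. The second step is close in spirit to a theorem of J. Diller, L. Ji and E. Riedl \cite{DJR26}, who used algebraic hyperbolicity to rule out rational double sections when the discriminant is a very general plane curve of degree at least $18$. Our discriminant is special, so their theorem does not apply.

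\subsection*{Organization of the paper}
We work over $\CC$. Section \ref{prel} collects what we need on conic bundles and Calabi-Yau pairs. In Section \ref{double} we study the double sections of $X$. Theorem \ref{main2} is proved in Section \ref{noCY}, and Theorem \ref{main1} in Section \ref{fam}.

\section{Conic bundles and Calabi-Yau pairs}\label{prel}
Here we fix the terminology and reduce the study of Calabi-Yau models of a conic bundle with large discriminant to that of Mori conic bundles. For singularities of pairs we follow \cite{Ko13}.

\begin{Definition}
A \emph{Calabi-Yau pair} $(Y,\Theta)$ consists of a normal projective variety $Y$ and an effective $\QQ$-divisor $\Theta$ such that $(Y,\Theta)$ is log canonical and $K_Y+\Theta\sim_\QQ 0$. A variety is birational to the pair if it is birational to $Y$.

A \emph{Mori fiber space} is a contraction $g:Y\rightarrow Z$ of normal projective varieties with $\dim Z<\dim Y$, of relative Picard number one, where $Y$ is $\QQ$-factorial and terminal and $-K_Y$ is $g$-ample. It is a \emph{Mori conic bundle} if $\dim Z=\dim Y-1$.
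\end{Definition}

\begin{say}\label{ram}
Let $W$ be a normal variety and $Q$ a smooth conic over $\CC(W)$. Along a prime divisor $\Delta\subset W$ the Brauer class of $Q$ has a residue in $\CC(\Delta)^*/\CC(\Delta)^{*2}$, and we say that $Q$ is \emph{ramified} along $\Delta$ if this residue is not trivial. If $Q=\{z_0^2-\beta z_1^2=\varphi z_2^2\}$, where $\beta$ is a unit and $\varphi$ is a uniformizer along $\Delta$, the residue is the class of $\beta_{|\Delta}$.

Suppose that $Q$ is ramified along $\Delta$. Then $Q$ has no $\CC(W)$-point, and no conic bundle with generic fiber $Q$ is smooth over the generic point of $\Delta$. If $Q$ has a point over a finite extension in which the valuation of $\Delta$ is unramified, then the residue becomes a square in the residue fields of that extension.
\end{say}

\begin{say}\label{mcb}
Let $g:Y\rightarrow Z$ be a Mori conic bundle. The following facts are standard, see \cite[Section 3]{Pr18}. The variety $Z$ is $\QQ$-factorial, and a prime divisor of $Y$ which does not dominate $Z$ is the preimage of a prime divisor of $Z$. Over an open subset $Z^\circ\subset Z$, with complement of codimension at least two, $Y$ and $Z$ are smooth and $g$ is a flat family of plane conics. Its discriminant $\Delta_g$ is reduced, and on $Z^\circ$ we have
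\begin{equation}\label{push}
g_*(K_{Y/Z}^2)\sim_\QQ-\Delta_g.
\end{equation}
\end{say}

\begin{Lemma}\label{can}
Let $W$ be a smooth projective variety, $\Delta\subset W$ a smooth prime divisor, and $m$ a positive integer such that $mK_W+\Delta$ is big. Let $Z$ be a normal $\QQ$-factorial projective variety birational to $W$, and $\Delta_Z$ the birational transform of $\Delta$, which is zero if $\Delta$ is contracted. Then $mK_Z+\Delta_Z$ is big.
\end{Lemma}
\begin{proof}
The pair $(W,\frac1m\Delta)$ is canonical. So, on a common resolution $W'$ of $W$ and $Z$, with strict transform $\Delta'$, the divisor $mK_{W'}+\Delta'$ is the pull-back of $mK_W+\Delta$ plus an effective divisor. It is therefore big, and so is its push-forward to $Z$.
\end{proof}

\begin{Lemma}\label{red}
If a uniruled variety is birational to a Calabi-Yau pair, then it is birational to a Calabi-Yau pair $(Y,\Theta)$ where $Y$ is the total space of a Mori fiber space.
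\end{Lemma}
\begin{proof}
Take a $\QQ$-factorial dlt modification of the given pair \cite[Theorem 1.34]{Ko13}, and then a $\QQ$-factorial terminalization of the underlying klt variety \cite[Corollary 1.4.3]{BCHM10}. Only divisors of non-positive discrepancy are extracted, so the crepant pull-back of the boundary is effective. A minimal model program for the canonical divisor ends with a Mori fiber space \cite[Corollary 1.3.3]{BCHM10}. Its steps are crepant for the pair, as the log canonical divisor is $\QQ$-linearly trivial.
\end{proof}

We will use the canonical bundle formula in the following form. It rests on the semi-ampleness of the moduli part in relative dimension one \cite{Ka97}, \cite[Theorem 8.1]{PS09}.

\begin{Proposition}\label{cbf}
Let $(Y,\Theta)$ be a Calabi-Yau pair and $g:Y\rightarrow Z$ a Mori conic bundle. For a prime divisor $P\subset Z$ let $c_P$ be the largest number such that $(Y,\Theta+c_Pg^*P)$ is log canonical over the generic point of $P$. Then there is a Calabi-Yau pair $(Z,\Theta_Z)$ with $\Theta_Z\geq\sum_P(1-c_P)P$.
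\end{Proposition}

The next statement is a version of Sarkisov's theorem \cite{Sa82}. We need it in all dimensions and for all Mori fiber spaces, so we include the usual Noether-Fano argument, compare \cite{Co00}.

\begin{Proposition}\label{sark}
Let $W$ be a smooth projective variety, and $Q$ a conic over $\CC(W)$ ramified along a smooth prime divisor $\Delta$ such that $4K_W+\Delta$ is big. If $g:Y\rightarrow Z$ is a Mori fiber space with $\CC(Y)=\CC(Q)$, then $\CC(Z)=\CC(W)$ as subfields of $\CC(Y)$.
\end{Proposition}
\begin{proof}
Choose an integer $\mu\geq 2$ and an ample divisor $H$ on $Z$ such that $M=-\mu K_Y+g^*H$ is very ample. Let $\widehat Y\rightarrow Y$ be a resolution which admits a morphism to $W$, with general fiber $\Phi\cong\PP^1$, and let $\widehat M$ be the pull-back of a general member of $|M|$. Define $\lambda>0$ by $(K_{\widehat Y}+\lambda\widehat M)\cdot\Phi=0$. Since $Y$ is terminal, $K_{\widehat Y}+\frac1\mu\widehat M$ is $\QQ$-linearly equivalent to the pull-back of $\frac1\mu H$ plus an effective divisor. Hence $\lambda\leq\frac1\mu$, and if equality holds then $\Phi$ maps to a point of $Z$.

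By \cite{BCHM10} the terminal pair $(\widehat Y,\lambda\widehat M)$ has a good minimal model $Y_1$ over $W$, and its ample model $W_1$ is birational to $W$. The divisor $\widehat M$ is mobile, so it is not contracted and $Y_1$ is terminal. A $K_{Y_1}$-minimal model program over $W_1$ ends with a Mori conic bundle $g':Y'\rightarrow W'$ with generic fiber $Q$. If $M'$ is the transform of $\widehat M$ then
$$K_{Y'}+\lambda M'\sim_\QQ g'^*L,\qquad \kappa(L)=\kappa(K_{\widehat Y}+\lambda\widehat M)=\kappa(K_Y+\lambda M)$$
for a $\QQ$-divisor $L$ on $W'$. Thus $\lambda M'\sim_\QQ g'^*(L-K_{W'})-K_{Y'/W'}$, and by (\ref{push}) we get, outside a subset of codimension two,
$$\lambda^2g'_*(M'^2)\sim_\QQ 4(L-K_{W'})-\Delta_{g'}.$$
The left hand side is effective because $M'$ is mobile. Moreover $\Delta_{g'}\geq\Delta_{W'}$ by (\ref{ram}), so $L$ is big by Lemma \ref{can}. Therefore $\kappa(K_Y+\lambda M)=\dim W$.

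If $\lambda<\frac1\mu$ the divisor $K_Y+\lambda M$ would be negative on the fibers of $g$. Hence $\lambda=\frac1\mu$, which gives $\CC(Z)\subset\CC(W)$ and $\dim Z=\dim W$. The two fields coincide since $\CC(Z)$ is algebraically closed in $\CC(Y)$.
\end{proof}

\begin{Corollary}\label{desc}
Let $W$ and $Q$ be as in Proposition \ref{sark}, and suppose that $\CC(Q)$ is the function field of a Calabi-Yau pair. Then there are a Calabi-Yau pair $(Y,\Theta)$ and a Mori conic bundle $Y\rightarrow Z$ with $\CC(Z)=\CC(W)$ and generic fiber $Q$. In particular, $W$ is birational to a Calabi-Yau pair.
\end{Corollary}
\begin{proof}
Apply Lemma \ref{red}, Proposition \ref{sark} and Proposition \ref{cbf}.
\end{proof}

\section{Double sections of a special conic bundle}\label{double}

\begin{say}\label{setup}
Fix $k\geq 74$ and a sextic $f=\ell_1\cdots\ell_6\in\CC[x_0,x_1]$ with pairwise non-proportional linear factors. After a linear change of $x_0,x_1$ we may assume that neither $x_0$ nor $x_1$ divides $f$. Consider the $\PP^2$-bundle over $\PP^2$ with Cox coordinates $x_0,x_1,x_2,y_0,y_1,y_2$, graded by the columns of
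$$
\left(\begin{array}{cccccc}
1&1&1&3-k&-3&0\\
0&0&0&1&1&1
\end{array}\right).
$$
Two forms $A,B\in\CC[x_0,x_1,x_2]$ of degrees $2k-6$ and $6$ define in it a conic bundle
\begin{equation}\label{XAB}
X_{A,B}=\{y_2^2=Ay_0^2+2x_2^ky_0y_1+By_1^2\}\rightarrow\PP^2
\end{equation}
with discriminant $\{x_2^{2k}-AB=0\}$. When this curve is smooth so is $X_{A,B}$, which is then rationally connected by \cite{GHS03}. By adjunction $\{y_0=0\}$ is an anti-canonical divisor of $X_{A,B}$. Completing the square, we can write the generic fiber as
\begin{equation}\label{norm}
(By_1+x_2^ky_0)^2-By_2^2=(x_2^{2k}-AB)y_0^2.
\end{equation}

In this section and in the next one $B=f$. Set $V=\CC[x_0,x_1,x_2]_{2k-6}$ and
$$\Delta_A=\{x_2^{2k}-Af=0\},\qquad V^\circ=\{A\in V\mid \Delta_A\text{ is smooth}\}.$$
The open set $V^\circ$ contains every $A\in V\cap\CC[x_0,x_1]$ such that $Af$ has distinct roots. We write $\KK=\CC(\PP^2)=\CC(s,u)$, where $s=x_1/x_0$ and $u=x_2/x_0$, and we denote by $Q_A$ the generic fiber of $X_{A,f}$. For $J\subset\{1,\dots,6\}$ we put $f_J(s)=\prod_{j\in J}\ell_j(1,s)$, and $f(s)=f(1,s)$. By (\ref{norm}) the residue of $Q_A$ along $\Delta_A$ is the class of $f(s)$.
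\end{say}

\begin{Lemma}\label{tors}
Let $A\in V^\circ$ and let $J$ be non-empty of even cardinality. Then $f_J(s)$ has even order at every point of $\Delta_A$, but it is not a square in $\CC(\Delta_A)$. In particular, $Q_A$ is ramified along $\Delta_A$.
\end{Lemma}
\begin{proof}
The line $\{\ell_j=0\}$ cuts on $\Delta_A$ the divisor $2kq_j$, where $q_j=\{\ell_j=x_2=0\}$. This gives the first assertion, and shows that $f_J(s)$ is a square if and only if the $2$-torsion line bundle
$$\OO_{\Delta_A}\Big(k\sum_{j\in J}q_j\Big)\otimes\OO_{\PP^2}(-|J|/2)$$
is trivial. The $2$-torsion of the relative Jacobian is finite and \'etale over the connected variety $V^\circ$, so it is enough to check non-triviality for a single $A$.

Take $A\in\CC[x_0,x_1]$ with $Af$ square-free. Then $\CC(\Delta_A)$ is the cyclic extension of $\CC(s)$ generated by a $2k$-th root of $A(1,s)f(s)$. Its only quadratic subextension is generated by the square root of this polynomial, and so it does not contain $\sqrt{f_J(s)}$.
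\end{proof}

Next we bound the tangency between $\Delta_A$ and an arbitrary curve. The method goes back to H. Clemens \cite{Cl86} and G. Xu \cite{Xu94}. For very general plane curves estimates of this kind are due to X. Chen \cite{Ch04} and to G. Pacienza and E. Rousseau \cite{PR07}.

\begin{Lemma}\label{tang}
Let $A\in V^\circ$ be very general. Let $\phi:G\rightarrow\PP^2$ be the normalization of an irreducible curve of degree $e$ and geometric genus $\gamma$, not contained in $\Delta_A\cup\{f=0\}$. Write $\phi^*\Delta_A=\sum_i n_ip_i$ with $n_i\geq 1$ and the $p_i$ distinct. Then
$$\sum_i(n_i-1)\leq 2\gamma-2+9e.$$
\end{Lemma}
\begin{proof}
For fixed $e,\gamma,(n_i)$ the data $(A,G,\phi,(p_i))$ form a family of finite type. We discard the countably many components of these families which do not dominate $V^\circ$. So it suffices to prove the inequality when there are an \'etale morphism $U\rightarrow V^\circ$ with $U$ irreducible, a smooth projective family of curves $\mathcal G\rightarrow U$ with disjoint sections $p_i$, and a morphism $\phi:\mathcal G\rightarrow\PP^2$ which is as in the statement on each fiber.

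Assume first that $\phi$ is not dominant. Then the image curve does not depend on $A$. On its normalization $G$ consider the linear system spanned by $x_2^{2k}$ and $fV$. Its fixed part is contained in $\phi^*\{f=0\}$. By Bertini's theorem, for general $A$ the moving part of $\phi^*\Delta_A$ is reduced and disjoint from the fixed part. Hence $\sum_i(n_i-1)\leq 6e\leq 2\gamma-2+9e$.

Now assume that $\phi$ is dominant, and let $G$ be the fiber over a general point of $U$. The tangent space of $U$ at this point is $V$. In local coordinates $(z,A)$ on $\mathcal G$ denote by $\phi_z$ and $\phi_a$ the derivatives of $\phi$ with respect to $z$ and in the direction $a\in V$. The expression $w(a)=(\phi_a\wedge\phi_z)\,dz$ does not depend on the choice of $z$, and defines a linear map
$$w:V\rightarrow H^0(G,\omega_G\otimes\phi^*\OO(3)).$$
It is not zero because $\phi$ is dominant. For linear forms $\ell,\ell'$ and a form $b$ of degree $2k-7$ set
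$$w(\ell,\ell',b)=\ell\, w(\ell'b)-\ell'\, w(\ell b)\in H^0(G,\omega_G\otimes\phi^*\OO(4)).$$

We claim that this section vanishes to order at least $n_i-1$ at $p_i$. Dehomogenize near $\phi(p_i)$, put $E=x_2^{2k}-Af$, and choose $z$ vanishing along the section $p_i$. Then $E\circ\phi$ is $z^{n_i}$ times a unit on $\mathcal G$. Differentiating we get
$$dE(\phi_z)\equiv 0,\qquad dE(\phi_a)\equiv (af)\circ\phi\pmod{z^{n_i-1}}.$$
So $\ell\phi_{\ell'b}-\ell'\phi_{\ell b}$ and $\phi_z$ are both annihilated by $dE$ modulo $z^{n_i-1}$. As $\Delta_A$ is smooth, $dE$ does not vanish at $\phi(p_i)$. The wedge product of the two vectors is then divisible by $z^{n_i-1}$, as claimed.

If some $w(\ell,\ell',b)$ is not zero we conclude that $\sum_i(n_i-1)\leq 2\gamma-2+4e$. Otherwise fix $\ell$ not vanishing identically on $G$. Replacing the linear factors of a monomial by $\ell$ one at a time, we find that $w(a)=a\,w_0$ for all $a\in V$, where $w_0=w(\ell^{2k-6})/\ell^{2k-6}$. Since $V$ has no base points and $w\neq 0$, this $w_0$ is a non-zero regular section of $\omega_G\otimes\phi^*\OO(9-2k)$. Therefore $\sum_i n_i=2ke\leq 2\gamma-2+9e$.
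\end{proof}

The function field of a double section of $X_{A,f}$ is a quadratic extension of $\KK$ over which $Q_A$ has a point. We can now determine those of small Kodaira dimension.

\begin{Proposition}\label{uniq}
Let $A\in V^\circ$ be very general, and let $\LL$ be a quadratic extension of $\KK$ with $Q_A(\LL)\neq\emptyset$. If $\LL$ is the function field of a surface of Kodaira dimension at most zero, then $\LL=\KK(\sqrt{f(s)})$.
\end{Proposition}
\begin{proof}
Write $\Delta=\Delta_A$. Let $R\subset\PP^2$ be the branch curve of $\LL/\KK$. It is reduced, of even degree $e>0$, and it determines $\LL$. We use the canonical resolution of a double plane \cite[Sections III.7 and V.22]{BHPV04}. It consists of a sequence of $r$ point blow-ups $\pi:S\rightarrow\PP^2$, with total exceptional divisors $E_1,\dots,E_r$, and of a smooth double cover $D\rightarrow S$ with function field $\LL$, branched along a smooth curve
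$$R'=\pi^*R-\sum_{i=1}^r2l_iE_i,\qquad l_i\geq 1.$$
Let $\Delta'\subset S$ be the strict transform of $\Delta$. If $\Delta\subset R$ then $2K_S+R'$ is big by Lemma \ref{can}, and $D$ is of general type. So $\Delta$ is not a component of $R$.

We first bound the singularities of $R$. Let $\chi=\chi(\OO_D)=1-q+p_g$. The formulas for a double cover read
$$\chi=2+\frac{e(e-6)}{8}-\frac12\sum_i l_i(l_i-1),\qquad K_D^2=\frac{(e-6)^2}{2}-2\sum_i(l_i-1)^2,$$
and hence
\begin{equation}\label{K4}
K_D^2-4\chi=10-3e+2\sum_i(l_i-1).
\end{equation}
As $\kappa(D)\leq 0$, the classification of surfaces gives $p_g\leq 1$, $\chi\leq 2$ and $K_D^2\leq 4\chi+5$. So (\ref{K4}) yields $2\sum_i(l_i-1)\leq 3e-5$ and $K_D^2\geq 4\chi+10-3e$. By Noether's formula
$$r+1=\rho(S)\leq h^{1,1}(D)=10\chi+2q-K_D^2\leq 6\chi+2q+3e-10\leq 3e+2.$$
Therefore
\begin{equation}\label{sing}
2\sum_i l_i\leq (3e-5)+2(3e+1)\leq 9e.
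\end{equation}
For the topological Euler characteristic we have
$$2(3+r)-\chi_{top}(R')=\chi_{top}(D)=12\chi-K_D^2\leq 8\chi+3e-10\leq 3e+6.$$
Write $R=R_0+R_1$, where $R_0$ is the union of the components contained in $\{f=0\}$, and let $e_0\leq 6$ and $e_1$ be the degrees of $R_0$ and $R_1$. Let $G_j\subset S$ be the strict transforms of the components of $R_1$, and $\gamma_j$ their genera. The remaining components of $R'$ are rational, and there are at most $r+e_0$ of them. Thus
\begin{equation}\label{gen}
\sum_j(2\gamma_j-2)\leq-\chi_{top}(R')+2(r+e_0)\leq 3e+2e_0.
\end{equation}

Now we use that $Q_A$ has an $\LL$-point. Write $\LL=\KK(\sqrt\beta)$ with $\beta$ a unit along $\Delta$. By (\ref{ram}) the function $f(s)$ is a square in $\CC(\Delta)(\sqrt{\beta_{|\Delta}})$. By Lemma \ref{tors} it follows that
\begin{equation}\label{res}
(\beta f(s))_{|\Delta}\text{ is a square in }\CC(\Delta),
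\end{equation}
and that $\beta_{|\Delta}$ has even order everywhere. Locally on $S$ the function $\beta$ is an equation of $R'$ times a square. So all the local intersection numbers of $R'$ and $\Delta'$ are even. In particular the exceptional components of $R'$, which have intersection number at most one with $\Delta'$, are disjoint from it.

If $G_j$ meets $\Delta'$ at a point with multiplicity $m$ then $m\geq 2$, and the order $m'$ of $\pi^*\Delta$ on $G_j$ at that point is at least $m$. Hence $m\leq 2(m'-1)$. By Lemma \ref{tang} and (\ref{gen}) we obtain
$$R'\cdot\Delta'\leq 2ke_0+2\sum_j(2\gamma_j-2)+18e_1\leq 2ke_0+6e+4e_0+18e_1.$$
On the other hand $\Delta$ is smooth, so (\ref{sing}) gives $R'\cdot\Delta'\geq 2ke-9e$. Comparing the two estimates we get
$$2ke_1\leq 33e_1+19e_0\leq 33e_1+114.$$
Since $k\geq 74$ this forces $e_1=0$.

So we may take $\beta=f_I(s)$ for a subset $I$ of even cardinality. If $J$ is the complement of $I$, then $f_J(s)$ is a square on $\Delta$ by (\ref{res}). By Lemma \ref{tors} the set $J$ is empty.
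\end{proof}

\section{A conic bundle with no Calabi-Yau model}\label{noCY}
We keep the notation of (\ref{setup}). In the next two lemmas $A\in V^\circ$, $(Y,\Theta)$ is a Calabi-Yau pair, and $g:Y\rightarrow Z$ is a Mori conic bundle with $\CC(Z)=\KK$ and generic fiber $Q_A$. Nothing is assumed about the birational map $Z\dashrightarrow\PP^2$.

Let $\Gamma\subset Z$ be a general member of a very ample linear system, and $\Sigma=g^{-1}(\Gamma)$. By (\ref{mcb}) the surface $\Sigma$ is smooth, and $\Sigma\rightarrow\Gamma$ is a conic bundle with reduced fibers. We denote by $\Phi$ the class of a fiber. The first lemma is a variant, with a boundary and over an arbitrary curve, of Koll\'ar's analysis of conic bundle surfaces in \cite{Ko17}.

\begin{Lemma}\label{bis}
The divisor $\Theta$ has a component $D$ of degree two over $Z$ whose coefficient $\theta$ is greater than $\frac56$. Moreover, a smooth projective model of $D$ has Kodaira dimension at most zero.
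\end{Lemma}
\begin{proof}
Put $\nu=-K_Z\cdot\Gamma$ and $\delta=\Delta_g\cdot\Gamma$. The divisor $14K_{\PP^2}+\Delta_A$ is ample and $Q_A$ is ramified along $\Delta_A$. So $14K_Z+\Delta_g$ is big by Lemma \ref{can}, and $\delta>14\nu$.

Let $\sum_i\theta_iD_i$ be the horizontal part of $\Theta$, and $d_i$ the degree of $D_i$ over $Z$. Then $0<\theta_i\leq 1$ and $\sum_i\theta_id_i=2$. Also $d_i\geq 2$, as $g$ has no rational section. The curves $C_i=D_{i|\Sigma}$ are reduced and have no common components. Set $C=\sum_i\theta_iC_i$ and $\omega=K_{\Sigma/\Gamma}=K_{Y/Z|\Sigma}$. The vertical part of $\Theta$ restricts to an effective sum of whole fibers, so
$$\omega+C\equiv m\Phi\quad\text{with}\quad m\leq\nu.$$
Since $\omega^2=-\delta$ by (\ref{push}), we have
\begin{equation}\label{sq}
\sum_i\theta_i^2C_i^2\leq C^2=4m-\delta.
\end{equation}
Let $r_i\geq 0$ be the degree of the ramification divisor of the normalization of $C_i$ over $\Gamma$. By adjunction $(\omega+C_i)\cdot C_i\geq r_i$, and so
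\begin{equation}\label{adj}
md_i=(\omega+C)\cdot C_i\geq r_i-(1-\theta_i)C_i^2.
\end{equation}
If $m<0$ then some $C_i^2$ is negative by (\ref{sq}), against (\ref{adj}). Hence $m\geq 0$, and $\delta>14m$. For $\theta_i<1$ the inequality (\ref{adj}) gives
\begin{equation}\label{low}
\theta_i^2C_i^2\geq-\frac{\theta_i}{1-\theta_i}\,\theta_id_i\,m.
\end{equation}
If all the $\theta_i$ were at most $\frac56$, then (\ref{sq}) and (\ref{low}) would give $4m-\delta\geq-10m$, a contradiction. So we may assume that $\theta_1>\frac56$. Then $d_1=2$, and we take $D=D_1$.

Now $\sum_{i>1}\theta_id_i<\frac13$, and (\ref{low}) yields $\sum_{i>1}\theta_i^2C_i^2\geq-m$. Therefore $\theta_1^2C_1^2\leq 5m-\delta<0$, and by (\ref{adj}) we get $r_1\leq 2m\leq 2\nu$.

Let $\overline D\rightarrow Z$ be the normalization of $Z$ in $\CC(D)$, and $R_Z$ its branch divisor. Then $r_1=R_Z\cdot\Gamma$, so $(2K_Z+R_Z)\cdot\Gamma\leq 0$. Thus $K_{\overline D}$ has non-positive degree on the preimage of $\Gamma$, which is ample. Every multiple of $K_{\overline D}$ has then at most one section up to scalars, and the same holds on a resolution of $\overline D$.
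\end{proof}

\begin{Lemma}\label{disc}
Let $R_Z\subset Z$ be the branch divisor of the extension $\CC(D)/\KK$. There is a Calabi-Yau pair $(Z,\Theta_Z)$ with $\Theta_Z\geq(\theta-\frac12)R_Z$.
\end{Lemma}
\begin{proof}
By Proposition \ref{cbf} it is enough to show that $c_P\leq\frac32-\theta$ for each component $P$ of $R_Z$. Take $p\in P\cap\Gamma$, and let $\Phi_p\subset\Sigma$ be the fiber over $p$. As $\Gamma$ is general, the pair $(\Sigma,\theta C_1+c_P\Phi_p)$ is log canonical near $\Phi_p$. The normalization of $C_1$ is ramified over $p$, so $C_1$ meets $\Phi_p$ in a single point $x$, with multiplicity two.

If $x$ is a node of $\Phi_p$, blowing it up gives $2-\theta-2c_P\geq 0$. Hence $c_P\leq 1-\frac\theta2\leq\frac32-\theta$. Otherwise choose local coordinates $(\tau,y)$ at $x$ with $\Phi_p=\{\tau=0\}$, and give them weights $(2,1)$. The equation of $C_1$ does not contain the monomial $y$, so its weighted order is at least two. The weighted blow-up gives $3-2\theta-2c_P\geq 0$.
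\end{proof}

The next lemma is where the curve of genus two $w^2=f(s)$ enters. The inequality (\ref{psef}) in its proof is an elementary case of the positivity of relative log canonical divisors, see \cite{CP19}.

\begin{Lemma}\label{six}
Let $(Z,\Theta_Z)$ be a Calabi-Yau pair with $\CC(Z)=\KK$, and let $R_Z$ be the branch divisor of $\KK(\sqrt{f(s)})/\KK$ on $Z$. If $\Theta_Z\geq cR_Z$ with $0\leq c\leq\frac12$, then $c\leq\frac13$.
\end{Lemma}
\begin{proof}
Let $Z'\rightarrow Z$ be a resolution on which $s$ defines a morphism $h:Z'\rightarrow\PP^1$. Its general fiber $F$ is a smooth rational curve. Let $\Xi$ be the sum of the strict transform of $\Theta_Z$ and of the reduced exceptional divisor, and let $H$ be the pull-back of an ample divisor of $Z$. By log canonicity $K_{Z'}+\Xi$ is $\QQ$-linearly equivalent to an effective exceptional divisor. So
$$(K_{Z'}+\Xi)\cdot H=0,\qquad \Xi\cdot F\geq 2.$$
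Choose a horizontal $\QQ$-divisor $0\leq\Xi_0\leq\Xi$ with $\Xi_0\cdot F=2$. Let $F_j$ run over the components of the fibers of $h$, with multiplicities $m_j$, and set
$$K_h=K_{Z'}-h^*K_{\PP^1}-\sum_j(m_j-1)F_j.$$
At a general point of $F_j$ there are analytic coordinates $(\tau,y)$ in which $h=\tau^{m_j}$, and $K_h$ is generated there by the relative differential $dy$. We claim that
\begin{equation}\label{psef}
(K_h+\Xi_0)\cdot H\geq 0.
\end{equation}

Take a finite cover of $\PP^1$ over which the components of $\Xi_0$ split into sections $T_i$, and let $\tilde h:\widetilde Z\rightarrow\widetilde C$ be the normalized base change. Define $K_{\tilde h}$ in the same way as $K_h$. The local description shows that it is the pull-back of $K_h$. For $i\neq i'$ let $\xi$ be a rational function on $\widetilde Z$ whose divisor has horizontal part $T_i-T_{i'}$. The relative differential $d\xi/\xi$ has simple poles along $T_i$ and $T_{i'}$, and no poles along the components of the fibers. So $K_{\tilde h}+T_i+T_{i'}$ is linearly equivalent to an effective divisor. The pull-back of $\Xi_0$ is $\sum_i c_iT_i$ with $0\leq c_i\leq 1$ and $\sum_i c_i=2$, hence it is a convex combination of the divisors $T_i+T_{i'}$. This proves (\ref{psef}).

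Let $b_j$ be the coefficient of $F_j$ in $\Xi$, and suppose that $F_j$ lies over one of the six roots of $f(s)$. If $m_j\geq 2$ then $m_j-1\geq cm_j$. If $m_j=1$ then $f(s)$ has order one along $F_j$. In this case $F_j$ is either exceptional over $Z$ or the transform of a component of $R_Z$, and $b_j\geq c$. In all cases $m_j-1+b_j\geq cm_j$. Therefore
$$0=(K_{Z'}+\Xi)\cdot H\geq(K_h+\Xi_0)\cdot H+(6c-2)F\cdot H.$$
Since $F\cdot H>0$, the inequality (\ref{psef}) gives $6c\leq 2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
We have $X=X_{A,f}$ with $A\in V^\circ$ very general. By (\ref{setup}) it is smooth and rationally connected, and $|-K_X|\neq\emptyset$.

Suppose that $X$ is birational to a Calabi-Yau pair. By Lemma \ref{tors} we may apply Corollary \ref{desc} with $W=\PP^2$ and $\Delta=\Delta_A$. We get $(Y,\Theta)$ and $g:Y\rightarrow Z$ as at the beginning of this section. Let $D$ and $\theta$ be given by Lemma \ref{bis}. The conic $Q_A$ has a point over $\CC(D)$, so $\CC(D)=\KK(\sqrt{f(s)})$ by Proposition \ref{uniq}. Then Lemmas \ref{disc} and \ref{six} give $\theta-\frac12\leq\frac13$. This contradicts $\theta>\frac56$.
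\end{proof}

\section{Smooth limits of varieties birational to Fano varieties}\label{fam}
We will use two known properties of varieties of Fano type. First, a normal projective image of a variety of Fano type is of Fano type \cite[Corollary 5.2]{FG12}. This applies to quotients by finite groups. Second, a variety of Fano type is birational to a klt Fano variety, namely the anti-canonical model of a small $\QQ$-factorialization, see \cite[Corollary 1.3.2]{BCHM10} and \cite[Section 2]{PS09}.

\begin{Lemma}\label{FT}
Let $W$ be a variety of Fano type with an action of a finite group $G$, let $\varphi\in\CC(W)^*$ be invariant, and let $\epsilon:G\rightarrow\{\pm 1\}$ be a character. Extend the action to $\CC(W)(\xi)$ by letting $\sigma\in G$ fix $\xi$ if $\epsilon(\sigma)=1$, and send it to $\varphi/\xi$ if $\epsilon(\sigma)=-1$. Then $\CC(W)(\xi)$ is the function field of a variety of Fano type on which $G$ acts regularly.
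\end{Lemma}
\begin{proof}
Write $\varphi=a/b$, where $a,b$ are pull-backs of sections of an ample line bundle on $W/G$, and let $\mathcal L$ be the pull-back of that line bundle. Consider the conic bundle
$$p:W'=\{z_0z_1=ab\,z_2^2\}\rightarrow W,$$
where $z_0,z_1$ take values in $\mathcal L$ and $z_2$ in $\OO_W$. It is flat over $W$ with integral generic fiber, Cohen-Macaulay and regular in codimension one. So $W'$ is a normal projective variety. Its function field is $\CC(W)(\xi)$ with $\xi=z_0/(bz_2)$. The group $G$ acts on $W'$ as required, the elements with $\epsilon(\sigma)=-1$ exchanging $z_0$ and $z_1$.

The Cartier divisor $T=\{z_2=0\}$ is $p$-ample, and it is the disjoint union of two sections. The relative differential $d\xi/\xi$ generates $\omega_{W'/W}(T)$. Let $(W,\Theta)$ be klt with $-(K_W+\Theta)$ ample. Then $K_{W'}+T+p^*\Theta\sim_\QQ p^*(K_W+\Theta)$, and $\xi$ defines a crepant birational map from $(W',T+p^*\Theta)$ to the product of $(W,\Theta)$ and $(\PP^1,0+\infty)$. So this pair is log canonical, and its only log canonical places are the two components of $T$.

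For a small rational $\eta>0$ the pair $(W',(1-\eta)T+p^*\Theta)$ is therefore klt. Its anti-log canonical divisor is $\QQ$-linearly equivalent to $\eta T-p^*(K_W+\Theta)$, which is ample.
\end{proof}

\begin{say}\label{pencil}
Fix a very general $A\in V^\circ$. In the notation of (\ref{XAB}) set
$$B_t=f+t\,x_0^5x_2,\qquad X_t=X_{A,B_t}.$$
The discriminant $\Delta_t$ of $X_t$ does not pass through $o=[0:0:1]$. For $t=0$ it is smooth and, as $A$ is general, transversal to the lines $\{x_0=0\}$ and $\{x_1=0\}$. The same then holds for $t$ in a neighborhood $T\subset\mathbb A^1$ of $0$, over which the $X_t$ form a smooth projective family.

Let $\FF_1$ be the blow-up of $\PP^2$ at $o$, and let $\FF_2\rightarrow\FF_1$ be the double cover branched along the strict transforms of these two lines. Its function field is $\KK(\sqrt s)$. The preimage of $\Delta_t$ in $\FF_2$ is smooth, so the conic bundles
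$$Y_t=X_t\times_{\PP^2}\FF_2$$
also form a smooth projective family over $T$. The covering involution of $\FF_2$ induces an involution $\iota$ of $Y_t$, and $Y_t/\iota$ is birational to $X_t$.
\end{say}

\begin{Proposition}\label{three}
For $t\in T\setminus\{0\}$ the variety $Y_t$ is unirational, and it is $\iota$-equivariantly birational to a variety of Fano type.
\end{Proposition}
\begin{proof}
Adjoin to $\KK$ elements $v,w$ with $v^2=s$ and $w^2=f(s)+tu$. Since $t\neq 0$ we have $u=(w^2-f(v^2))/t$, so the resulting field is $\CC(v,w)$. It is Galois over $\KK$. The Galois group $G\cong(\ZZ/2\ZZ)^2$ is generated by $\iota:v\mapsto-v$ and $\sigma:w\mapsto-w$, and it acts linearly on the plane $W=\PP^2$ with affine coordinates $v,w$.

In the chart $x_0=y_0=1$ set $\xi=B_ty_1+u^k+wy_2$ and $\varphi=u^{2k}-AB_t$. By (\ref{norm}) we have $\CC(Y_t)(w)=\CC(v,w)(\xi)$, with $\iota(\xi)=\xi$ and $\sigma(\xi)=\varphi/\xi$. In particular $Y_t$ is unirational. By Lemma \ref{FT} this field has a model $W'$ of Fano type on which $G$ acts. The quotient $W'/\sigma$ is of Fano type, carries the involution $\iota$, and has function field $\CC(Y_t)$.
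\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
We construct, by induction on $n\geq 3$ and shrinking $T$ around $0$ at each step, a smooth projective family $\mathcal Y_n\rightarrow T$ of rationally connected $n$-folds with a fiberwise non-trivial involution $\iota$ such that
\begin{itemize}
\item[(a)] for $t\neq 0$ the fiber $Y_{n,t}$ is unirational and $\iota$-equivariantly birational to a variety of Fano type;
\item[(b)] $Y_{n,0}/\iota$ is not birational to a Calabi-Yau pair.
\end{itemize}
The fixed locus of $\iota$ is smooth over $T$. After blowing it up we may assume that it is a divisor. Then $\mathcal X_n=\mathcal Y_n/\iota$ is smooth and projective over $T$, with fibers $X_{n,t}=Y_{n,t}/\iota$. By the two properties recalled at the beginning of this section, $\mathcal X_n\rightarrow T$ is a family as in the statement.

For $n=3$ we take the family $Y_t$ in (\ref{pencil}). Here (a) is Proposition \ref{three} and (b) is Theorem \ref{main2}.

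Suppose that $\mathcal Y_n\rightarrow\mathcal X_n$ has been constructed. Choose a sufficiently ample line bundle $\mathcal L$ on $\mathcal X_n$, and a section $F$ of $\mathcal L^{2}$ whose restriction to $X_{n,0}$ is general. Its zero locus $\Delta\subset X_{n,0}$ is smooth and not contained in the branch locus, the preimage of $\Delta$ in $Y_{n,0}$ is smooth and irreducible, and $4K_{X_{n,0}}+\Delta$ is ample. Define
$$\mathcal Y_{n+1}=\{z_0z_1=Fz_2^2\}\rightarrow\mathcal Y_n,$$
where $z_0,z_1$ take values in the pull-back of $\mathcal L$. We let $\iota$ act on $\mathcal Y_n$ and exchange $z_0$ and $z_1$. The discriminant of this conic bundle is smooth over a neighborhood of $0\in T$, and hence so is $\mathcal Y_{n+1}$. Its fibers are rationally connected by \cite{GHS03}.

Trivializing $\mathcal L$ at the generic point of $X_{n,t}$, the section $F$ becomes a non-zero rational function $\varphi_t$, and
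$$\CC(Y_{n+1,t})=\CC(Y_{n,t})(\xi),\qquad \iota(\xi)=\varphi_t/\xi.$$
So (a) for $n+1$ follows from (a) for $n$ and Lemma \ref{FT}.

Finally, write $\CC(Y_{n,0})=\CC(X_{n,0})(\sqrt\beta)$ with $\beta$ a unit along $\Delta$. The field of invariants $\CC(Y_{n+1,0})^\iota$ is generated over $\CC(X_{n,0})$ by
$$x=\frac{\xi+\iota(\xi)}{2},\qquad y=\frac{\xi-\iota(\xi)}{2\sqrt\beta},$$
and it is the function field of the conic $x^2-\beta y^2=\varphi_0$. The preimage of $\Delta$ is irreducible, so $\beta_{|\Delta}$ is not a square and this conic is ramified along $\Delta$. If $Y_{n+1,0}/\iota$ were birational to a Calabi-Yau pair, then so would be $X_{n,0}$ by Corollary \ref{desc}. Thus (b) for $n+1$ follows from (b) for $n$.
\end{proof}

\begin{Remark}
The $3$-fold of Theorem \ref{main2} is also the central fiber of the family $X_{A,f+tx_2^6}$, which is smooth near $t=0$. For $t\neq 0$ the divisor $\{y_0=0\}$ is a double plane branched along a smooth sextic. So a smooth limit of $3$-folds containing a smooth anti-canonical $K3$ surface need not be birational to a Calabi-Yau pair.
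\end{Remark}

\begin{Remark}
The Fano models in Theorem \ref{main1} are only claimed to be klt. Our results do not decide whether a smooth limit of varieties birational to smooth, or terminal, Fano varieties is birational to a variety of Fano type.
\end{Remark}

\end{document}
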